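# The dynamical Mordell–Lang conjecture for affine surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical Mordell–Lang conjecture in characteristic zero for every endomorphism of every affine surface. We also prove it for every rational surface map of small topological degree, in particular for every birational surface map with first dynamical degree greater than one.

## 1. Introduction

Let $f$ be a self-map of a variety $X$ in characteristic zero, $P$ a point with well-defined orbit, and $V\subset X$ a closed subset. The dynamical Mordell–Lang conjecture (DML) of Ghioca and Tucker [GT] predicts that $\{n: f^n(P)\in V\}$ is a finite union of arithmetic progressions, singletons allowed.

**Previous results.** The two principal known cases are:

- étale endomorphisms, by Bell [Be] and Bell–Ghioca–Tucker [BGT];
- endomorphisms of $\mathbb A^2$, by Xie, over $\overline{\mathbb Q}$ in [X2] and over $\mathbb C$ in [X3], after the birational case [X1].

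DML is also known for certain skew-linear maps [GX] and for split maps of an affine curve times a projective curve [XYZ]. Xie and Yang [XY] proved it for *morphisms* of projective surfaces with $\lambda_1>\lambda_2$, or with $\lambda_1$ not a root of an integer. Here $\lambda_1$ is the first dynamical degree and $\lambda_2$ the topological degree. Yang and Zheng [YZ] treat curves under regular endomorphisms of $\mathbb A^N$, assuming a bound on multiplicities at infinity.

**New results.**

**Theorem A.** *DML holds for every endomorphism of an affine variety of dimension at most two over a field of characteristic zero. The variety may have arbitrary singularities.*

Equivalently, DML holds for any polynomial map of $\mathbb A^N$ and any point whose orbit closure has dimension at most two.

**Theorem B.** *DML holds for every dominant rational self-map of a projective surface in characteristic zero with $\lambda_2<\lambda_1$.*

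Theorem A extends Xie's theorem from $\mathbb A^2$ to all affine surfaces, and the proof does not use his theorem. Theorem B removes the assumption in [XY] that the surface map is a morphism.

**Method.** The starting point is the idea of Jonsson and Wulcan [JW], who control heights along a polynomial orbit through divisors at infinity. They find two regimes: either the orbit is trapped near a superattracting point at infinity and its height grows at rate $\lambda_1$, or the height grows much more slowly. We apply this to a curve that the orbit meets infinitely often. Proposition 2.3 is a version of the dichotomy, and §7 uses the trap.

The backward chain of curves, combined with the theorems of Siegel and Northcott, comes from [X2]. The valuative tools are those of Favre–Jonsson [FJ1, FJ2], extended to affine surfaces by Abboud [Ab]. Non-expanding metrics on valuation spaces appear in [GR]. Viewing limits of heights as nef curve classes is an idea from Ben Yaacov and Hrushovski's globally valued fields. Related height dichotomies appear in [X4].

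## 2. Chains of curves and heights

This section treats both theorems.

### Reduction

All data are defined over a finitely generated field $K$. We work over $k=\overline K\subset\mathbb C$ and freely replace $K$ by finite extensions. Put $P_n=f^n(P)$.

The closures of the tails of the orbit stabilize, and $f$ cyclically permutes the components of the stable closure. Splitting the orbit into progressions, we may assume it is dense in an irreducible variety. Dimension at most one is trivial. After normalization we may therefore assume:

> $X$ is a normal surface, $f$ is dominant, and the orbit of $P$ is Zariski dense.

The $P_n$ are then distinct, and each subsequence $(P_{i+mn})_n$ is dense. A rational map from $X$ to a projective variety is defined outside a finite set, hence at $P_n$ for all large $n$.

Call an irreducible curve *heavy* if it contains infinitely many $P_n$. We must show that no heavy curve exists.

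The image of a heavy curve is heavy, and so is some component of its preimage. Thus a heavy curve belongs to a *chain*: a sequence $(C_j)_{j\in\mathbb Z}$ of heavy curves with $\overline{f(C_j)}=C_{j+1}$. The $C_j$ are distinct, since a periodic heavy curve would contradict density.

For any $i$ and $m$, the sequence $(C_{i+mj})_j$ is a chain for $f^m$ and one of $P_0,\dots,P_{m-1}$. We call this *passing to an iterate*. The residue class $i$ is ours to choose.

**Lemma 2.1.** *Let $(C_j)$ be a chain.*

*(a) No nonconstant rational map from $X$ to a curve is constant on $C_j$ for all large $j$.*

*(b) If $X$ is affine and $f$ is a morphism, the $C_j$ with $j\ll0$ do not all lie on a curve in a Chow variety of a projective closure of $X$.*

*Proof.* Choose $n_1<n_2<\cdots$ with $P_{n_i}\in C_0$. Then $P_n\in C_{n-n_i}$ for $n\ge n_i$. So for any $J$, the number of curves $C_j$ with $j\geq J$ through $P_n$ tends to infinity with $n$. This proves (a), since fibres have boundedly many components.

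For (b), let $M$ be the closure of $\{C_j:j\le J\}$, with $J$ so negative that $M$ no longer depends on $J$. Suppose $M$ is a curve. For $n\ge0$, the pairs $(\Gamma,\Gamma')\in M^2$ with $f^n(\Gamma\cap X)\subset\Gamma'$ form a closed set. Its first projection contains all $C_j$ with $j\le J-n$, so it equals $M$. Hence every $C_j$ is a component of a member of $M$. But outside a finite set, each point lies on boundedly many members of $M$. This is a contradiction. ∎

### Divisors

Write $\lambda=\lambda_1$ and $\delta=\lambda_2$, so $\delta\le\lambda^2$. Fix a normal projective closure $\bar X$ and an ample divisor $H$ on it. A *model* is a smooth projective surface with a birational morphism to $\bar X$. We identify real divisors on models with their pullbacks. Then $f^*D$ is defined, and $f^*D\cdot f^*D'=\delta\,D\cdot D'$. Put $d_n=f^{n*}H\cdot H$.

For Theorem B, let $W$ be the space of all divisors on all models.

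For Theorem A, embed $X$ in $\mathbb A^N$ by functions $\varphi_1,\dots,\varphi_N$. Let $\bar X$ be the normalization of its closure and $H$ the hyperplane at infinity. Fix a model $Y_0$ whose boundary $\Delta=\operatorname{Supp}H$ has simple normal crossings. A *completion* is obtained from $Y_0$ by repeatedly blowing up boundary points, and its boundary is again written $\Delta$. Let $W$ be the space of boundary divisors on completions.

In both cases $W$ has countable dimension, $H\in W$, and $f^*W\subset W$. For a linear form $\ell$ on $W$, put $f_*\ell=\ell\circ f^*$. Convergence of forms means pointwise convergence.

Let $\mathcal H$ be the closure of the classes of $W$ in the Picard–Manin Hilbert space of [BFJ]. The intersection form on $\mathcal H$ is Lorentzian, and $f^*$ is a bounded operator. Put
$$\mathcal C=\{\alpha\in\mathcal H:\alpha^2\ge0,\ \alpha\cdot H>0\},\qquad \mathcal C_1=\{\alpha\in\mathcal C:\alpha\cdot H=1\}.$$
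We identify $\alpha$ with the form $D\mapsto\alpha\cdot D$. Both $f^*$ and $f_*$ preserve $\mathcal C$. The Hodge index theorem gives the following.

- **(H1)** For $\alpha,\beta\in\mathcal C$ we have $\alpha\cdot\beta\ge0$, with equality only if they are proportional and of square zero.
- **(H2)** For $\alpha,\beta,\gamma\in\mathcal C$ we have $\alpha^2(\beta\cdot\gamma)\le2(\alpha\cdot\beta)(\alpha\cdot\gamma)$.
- **(H3)** $\mathcal C_1$ is bounded and weakly compact, and convergence in it is weak convergence. It contains every form $\ell$ with $\ell(H)=1$ that is given by a nef class on each model. Indeed, such a form satisfies $\ell(D)^2\le -D^2/H^2$ when $D\cdot H=0$.

For a chain, put $c_0=1$ and $c_{j+1}=c_j\deg(f|_{C_j})$. Using strict transforms, define
$$\ell_j(D)=c_j\,(C_j\cdot D),\qquad t_j=\ell_j(H).$$
Then $f_*\ell_j=\ell_{j+1}$ and $1\le c_{j+1}/c_j\le\delta$.

### Heights

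We use Moriwaki's heights over $K$ [Mo]. They are additive and functorial up to bounded functions, and bounded below outside base loci. Ample heights have the Northcott property for points of bounded degree. Put $h_n=h_H(P_n)$. Then $h_n\to\infty$ and $h_{f^*D}(P_n)=h_D(P_{n+1})+O(1)$.

**Lemma 2.2.** *(a) Any sequence of forms $\ell_j/t_j$ with $|j|\to\infty$ has a subsequence converging to a point of $\mathcal C_1$.*

*(b) Any sequence of forms $D\mapsto h_D(P_n)/h_n$ with $n\to\infty$ has a convergent subsequence. The limit lies in $\mathcal C_1$, or equals $D\mapsto(C\cdot D)/(C\cdot H)$ for a heavy curve $C$.*

*Proof.* (b) If infinitely many of the points lie on one irreducible curve, we get the second alternative. Otherwise the sequence eventually leaves every curve. For any divisor $D$ on a model, $mH\pm D$ is big for large $m$. So the ratios are bounded and a diagonal subsequence converges. The limit is nonnegative on big classes, so on each model it is given by a nef class. Apply (H3).

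The proof of (a) is the same, since the $C_j$ are distinct. ∎

Suppose now that $\delta<\lambda^2$. By [BFJ, Theorem 3.5 and Corollary 3.6], there are $\theta\in\mathcal C_1$ and a form $\tau$ with $\tau(H)>0$ such that
$$\lambda^{-n}f^{n*}D\to\tau(D)\,\theta\quad\text{in norm, for all }D\in W.\tag{1}$$
It follows that $f^*\theta=\lambda\theta$, $\theta^2=0$, $f_*\theta=(\delta/\lambda)\theta$ and $f_*\tau=\lambda\tau$. Fix $\kappa$ with $\delta/\lambda<\kappa<\lambda$. By (1) and (H1),
$$\alpha\in\mathcal C_1,\quad \alpha(f^{n*}H)=O(\kappa^n)\quad\Longrightarrow\quad\alpha=\theta.\tag{2}$$
Call a chain *slow* if $t_{j+1}\le\kappa t_j$ for all large $j$.

**Proposition 2.3.** *Suppose $\delta<\lambda^2$ and no chain is slow. Then for every chain, $\ell_j/t_j\to\tau/\tau(H)$ as $j\to-\infty$.*

*Proof.* Let $\Lambda\subset\mathcal C_1$ be the set of limit points. It is compact, and $\alpha\mapsto f_*\alpha/\alpha(f^*H)$ maps it onto itself.

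We first show that $\theta\notin\Lambda$. Put $\rho_n=h_{n+1}/h_n$. As $n\to\infty$ with $P_n\in C_j$, we have $\rho_{n+i}\to t_{j+i+1}/t_{j+i}$ for each $i\ge0$. The chain is not slow, so $\rho_n\ge\kappa$ infinitely often.

If $\theta\in\Lambda$, there are also arbitrarily long and late runs of indices with $\rho_n<\kappa$. So we can find $n_i\to\infty$ with
$$\rho_{n_i}\ge\kappa,\qquad \rho_n<\kappa\quad(n_i<n\le n_i+i).$$
Let $\ell$ be a limit along $(n_i)$ as in Lemma 2.2(b). Then $\ell(f^*H)\ge\kappa$, and $\ell(f^{(m+1)*}H)\le\kappa\,\ell(f^{m*}H)$ for $m\ge1$. As no chain is slow, $\ell$ does not come from a heavy curve. So $\ell=\theta$ by (2). But $\theta(f^*H)=\delta/\lambda<\kappa$, a contradiction.

By (H1) and compactness, $\alpha\cdot\theta$ is bounded away from zero on $\Lambda$. Each $\alpha\in\Lambda$ is proportional to $f^n_*\alpha_n$ for some $\alpha_n\in\Lambda$. By (1),
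$$\alpha(D)=\frac{\alpha_n(f^{n*}D)}{\alpha_n(f^{n*}H)}\longrightarrow\frac{\tau(D)}{\tau(H)}.\qquad∎$$

**Proof of Theorem B.** Since $\delta<\lambda$, we can take $\kappa<1$. No chain is slow, because $t_j\ge c_j\ge1$ for $j\ge0$. If a chain exists, Proposition 2.3 gives $t_{j+1}/t_j\to\lambda$ as $j\to-\infty$. Hence $t_{-n}^{1/n}\to1/\lambda$. But $t_{-n}\ge c_{-n}\ge\delta^{-n}$, contradicting $\delta<\lambda$. ∎

## 3. First reductions for affine surfaces

From now on $X$ is affine and $f$ is a morphism. We fix a chain and seek a contradiction.

The orbit lies in $R^N$ for a finitely generated ring $R\subset K$. A heavy curve is therefore defined over $K$ and has infinitely many $R$-points. Siegel's theorem over finitely generated rings ([La]; see [X3, §3.1]) gives:

> **(S)** Every heavy curve is rational and has at most two branches at infinity. These branches have degree at most two over $K$.

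**Lemma 3.1.** *We have $H^1(Y_0,\mathcal O)=0$, and $\Delta$ is a tree of rational curves.*

*Proof.* The Albanese map contracts every $C_j$. Its image is therefore not a surface, and by Lemma 2.1(a) it is not a curve. So $H^1(Y_0,\mathcal O)=0$.

The divisor $\Delta$ is connected, being the support of the big and nef divisor $H$. By the adjunction sequence, it suffices to show that $H^0(K_{Y_0}+\Delta)=0$. Otherwise $f^*$ acts injectively on this finite-dimensional space. We get a nonzero 2-form $\omega$, regular on the resolution $Y_0\setminus\Delta$ of $X$, with $f^*\omega=c\,\omega$ and $c\ne0$.

Enlarge $R$ so that $c$ and $2\cdot\delta!$ are units and the following hold in every geometric fibre: $X$ is normal and integral, $Y_0\setminus\Delta$ resolves it, $f$ has degree $\delta$, and $\omega\ne0$. By Lech's embedding theorem (see [Be]), $R$ embeds in some $\mathbb Z_p$. Necessarily $p>\max(2,\delta)$. Modulo $p$ the orbit falls into a cycle. Let $x$ be a point of this cycle, $\mathfrak m$ its maximal ideal on the special fibre, and $F$ an iterate of $f$ fixing it.

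*Claim: $F^*$ is invertible on $\mathfrak m/\mathfrak m^2$.*

Work over $\overline{\mathbb F}_p$. For a divisorial valuation $\nu=t\operatorname{ord}_E$, put $A(\nu)=t(1+\operatorname{ord}_E\omega)$. Since $p>\delta$, all ramification of $f$ is tame. Hence $A(f_*\nu)=A(\nu)$.

There is a constant $B$ such that, for every divisorial $\nu$ centred at $x$,
$$\nu(\psi)\le B\,A(\nu)\qquad\text{for all }\psi\in\mathfrak m\setminus\mathfrak m^2.\tag{3}$$
Indeed, Izumi's inequality [Re] bounds the orders of such $\psi$ along the exceptional curves over $x$. Intersecting $\operatorname{div}\psi$ with these curves then bounds its multiplicity, by some $B$, at every point of the resolution over $x$. On a smooth surface an effective $\mathbb Q$-divisor of multiplicity at most one is log canonical, by induction on blow-ups. Since $\omega$ is regular, $A$ is at least the log discrepancy, and (3) follows.

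Suppose the claim fails. For each $n\geq2$, the Fitting decomposition of $\mathfrak m/\mathfrak m^n$ gives $\psi\in\mathfrak m\setminus\mathfrak m^2$ and $l$ with $F^{l*}\psi\in\mathfrak m^n$. Applying (3) to $F^l_*\nu$, for a fixed $\nu$, gives $n\,\nu(\mathfrak m)\le BA(\nu)$. This is false for large $n$, which proves the claim.

We now follow the $p$-adic method of [BGT]. Lifting a basis of $\mathfrak m/\mathfrak m^2$ embeds the residue class of $x$ in $(p\mathbb Z_p)^r$. The map $F$ lifts to a power series map $\tilde F$ over $\mathbb Z_p$ whose linear part is invertible modulo $p$. The map $u\mapsto p^{-1}\tilde F(pu)$ reduces to an invertible affine map. So some iterate of it is congruent to the identity modulo $p$.

By [Po, Theorem 1], the orbits of that iterate are interpolated by analytic functions on $\mathbb Z_p$. Thus the orbit of $P$ splits, up to finitely many terms, into finitely many progressions on which an equation of $C_0$ is an analytic function of the index. By density none of these functions vanishes identically. By Strassmann's theorem each has finitely many zeros. So $C_0$ is not heavy, a contradiction. ∎

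**Lemma 3.2.** *We have $\lambda>1$.*

*Proof.* No iterate of $f$ is birationally conjugate to an automorphism of a quasi-projective surface. Otherwise a tail of the orbit would transfer to a dense orbit meeting a curve infinitely often, contrary to [BGT, Theorem 1.3].

Suppose $\lambda=1$. Then $f$ is birational. By [DF, Theorem 0.2] and the preceding paragraph, $f$ preserves a rational fibration. Its base is rational by Lemma 3.1. So on $\mathbb P^1\times\mathbb P^1$ the map has the form
$$(x,y)\mapsto(g(x),M(x)\cdot y),\qquad M\in\mathrm{PGL}_2(k(x)).$$
The automorphism $g$ has infinite order, by density. All $C_j$ are horizontal, by Lemma 2.1(a).

Let $E$ be the union of the horizontal curves along which some $\varphi_i$ has a pole. It is nonempty. The map $f$ permutes all horizontal curves and pulls components of $E$ back to components of $E$, so $E$ is invariant. Outside a fixed finite set, a branch of $C_j$ meeting $E$ is a branch at infinity. By (S), $\#(C_j\cap E)$ is bounded.

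Call $x$ *bad* if $M$ degenerates at $x$. For an infinite $g$-orbit containing bad points, choose points $x_-$ before them all and $x_+=g^l(x_-)$ after them all. Suppose the matrix of $f^l$ has rank one at $x_-$. Then $f^l$ sends the fibre over $x_-$, minus a point $z_-$, to a point $z_+$. Hence $z_-\in E$ or $z_+\in E$. Likewise, for each $j$, either $z_-\in C_j$ or $z_+\in C_{j+l}$.

Suppose $z_-\in E$. If $z_-\in C_j$, then $f^{-i}(z_-)\in C_{j-i}\cap E$ for all $i\ge0$, and these points are distinct. The bound on $\#(C_j\cap E)$ shows that $z_-$ lies on only finitely many $C_j$. So $z_+\in C_j$ for all $j\ll0$. Then $f^i(z_+)\in C_0\cap C_1$ for all large $i$, which is absurd. The case $z_+\in E$ is symmetric, reversing time.

So each such $f^l$ is an isomorphism near the fibre over $x_-$. Transport the local $\mathbb P^1$-bundle at $x_-$ by $f^i$ to the points $g^i(x_-)$, for $0<i<l$. On the modified bundle, $f$ is an automorphism away from the fibres over the finitely many cycles containing bad points. This contradicts the first paragraph. ∎

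There remain three cases, each preserved by iteration:

- *loxodromic*: $\delta<\lambda^2$;
- *elliptic*: $\delta=\lambda^2>1$ and $d_n=O(\lambda^n)$;
- *parabolic*: $\delta=\lambda^2>1$ and $d_n/\lambda^n$ is unbounded.

## 4. Valuations at infinity

### The tree

A *valuation* means a semivaluation $\nu:k[X]\to\mathbb R\cup\{+\infty\}$ that is trivial on $k$ and takes a negative value. It has a centre in the boundary of each completion, and it defines a form on $W$. We have $\nu(H)=\max_i(-\nu(\varphi_i))>0$.

Let $\mathcal V$ be the space of valuations with $\nu(H)=1$, and put $\bar\nu=\nu/\nu(H)$. The form $f_*\nu$ is a valuation or zero. Where it is nonzero, its normalization $f_\bullet\nu$ depends continuously on $\nu$.

We use the following standard facts ([FJ1, §3.9 and Chapter 6], [Ab]).

**(V1)** The space $\mathcal V$ is the inverse limit of the dual graphs $\Gamma_Y\subset\mathcal V$ of the completions, under retractions $r_Y$. By Lemma 3.1 it is a compact tree. The vertices of $\Gamma_Y$ are the points $v_E=\operatorname{ord}_E/b_E$, where $b_E=\operatorname{ord}_EH$. An edge consists of the monomial valuations at a crossing point, with weights $(u,v)$. These are divisorial if $u/v\in\mathbb Q$, and are called *irrational* otherwise.

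A point in no $\Gamma_Y$ is an end of the tree. It is centred at a smooth point of $\Delta$ on a cofinal set of completions. Distinct points of $\mathcal V$ have disjoint centres on some completion, and are linearly independent as forms.

**(V2)** Let $p\in E$ be a smooth point of $\Delta$. The valuations centred at $p$ form a component $U(p)$ of $\mathcal V\setminus\{v_E\}$. For $x,y\in U(p)$, we have $x\in[v_E,y]$ if and only if $x\le y$ on $\mathcal O_{Y,p}$.

**(V3)** The length element $d\sigma=|u\,dv-v\,du|$ on edges is compatible with blow-ups. The *depth* of a point is its distance to $\Gamma_0=\Gamma_{Y_0}$. The valuation of a curve branch has infinite depth.

We record some consequences.

**Finite sums.** *If $\alpha\in\mathcal C$ is a finite sum of valuations, each summand $\eta$ has finite depth.* Let $y$ be divisorial on the path from $\Gamma_0$ to $\bar\eta$. Let $D\in W$ take at $\nu\in\mathcal V$ the length of the common part of the paths from $\Gamma_0$ to $\nu$ and to $y$. The self-intersection of an exceptional divisor is minus the Dirichlet energy of its function on the dual graph. So $D\cdot H=0$ and $D^2=-\operatorname{depth}y$. Thus $\eta(H)\operatorname{depth}y\le\alpha(D)=O(\sqrt{\operatorname{depth}y})$, which bounds the depth.

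Let $\alpha_Y$ be the projection of such an $\alpha$ to $\mathrm{NS}(Y)_{\mathbb R}$. It is a boundary class, and $\alpha_Y\to\alpha$. If $Y'$ is the blow-up of a boundary point $p$, with exceptional curve $E_p$, then
$$\alpha_{Y'}=\alpha_Y-\alpha(E_p)E_p.\tag{4}$$
Here $\alpha(E_p)\ge0$, and it vanishes unless $p$ is the centre of a summand. In particular, if all summands are divisorial, then $\alpha=\alpha_Y$ for some $Y$.

**Monomial germs.** Suppose $f$ maps a crossing point regularly to a crossing point. Since $f(X)\subset X$, its two components are monomials times units, with an exponent matrix $M$. If $\det M\ne0$, the units can be absorbed into analytic coordinates. Then $|\det M|$ is the local degree, so $|\det M|\le\delta$. Moreover $f_*$ sends monomial valuations to monomial valuations, acting on the weights by $M$.

**Germs along a divisor.** Suppose $f_*\operatorname{ord}_E=e\operatorname{ord}_{E'}$, with induced map $f_E:E\to E'$. Then $e\deg f_E\le\delta$. Let $f_E$ have local degree $m$ at $q$. Choose coordinates $(z,w)$ at $q$ with $E=\{z=0\}$ and $\Delta\subset\{zw=0\}$. Choose $(z',w')$ likewise at $f_E(q)$. For large $L$, at the origin of the chart $(z/w^L,w)$,
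$$z'\circ f=z^ew^a\cdot\text{unit},\qquad w'\circ f=w^m\cdot\text{unit},\qquad a\in\mathbb Z.\tag{5}$$
The *slope* of a valuation centred at $q$ is $s=\nu(w)/\nu(z)>0$. For small $s$, its image is centred at $f_E(q)$ and has slope $ms/(e+as)$. If valuations centred at $q$ converge to $v_E$, their slopes tend to zero, because their values on $E_q$ do.

**Bounded growth.** Put $G_n(\nu)=\lambda^{-n}\nu(f^{n*}H)=\lambda^{-n}\max_i\{0,-\nu(\varphi_i\circ f^n)\}$. By (V2), $G_n$ is nonincreasing along paths leaving $\Gamma_0$. Furthermore:

> **(B)** If $d_n=O(\lambda^n)$, the $G_n$ are uniformly bounded and uniformly Lipschitz on each $\Gamma_Y$.

Indeed, the zero and polar divisors of $\varphi_i\circ f^n$ on $Y$ have degree $O(\lambda^n)$. So the vertices of its Newton polygons at crossing points are $O(\lambda^n)$.

**Lemma 4.1.** *Let $G:\mathcal V\to[0,\infty)$ be continuous on each $\Gamma_Y$, and extend it homogeneously. Put $d_G(x,y)=\int_{[x,y]}G^{-2}d\sigma$. Then $d_G$ is lower semicontinuous. If $G(f_*\nu)=\lambda G(\nu)>0$ on $[x,y]$, then*
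$$d_G(f_\bullet x,f_\bullet y)\le d_G(x,y).$$

*Proof.* A compact segment in the interior of $[x,y]$ lies in $[x',y']$ for $x',y'$ near $x,y$. This gives semicontinuity, and reduces the inequality to divisorial $x,y$.

Choose $Y$ containing their images. Choose $Y'$ containing $x,y$ such that $f:Y'\dashrightarrow Y$ is regular along the boundary. The path $r_Yf_\bullet[x,y]$ covers $[f_\bullet x,f_\bullet y]$. On each edge of $\Gamma_{Y'}$ in $[x,y]$ this path is constant or is given by a monomial germ with $\det M\ne0$. In the second case the homogeneous element $|u\,dv-v\,du|/G^2$ is multiplied by $|\det M|/\lambda^2\le1$. ∎

### Backward limits of branches

The preimage in $C_j$ of a branch at infinity of $C_{j+1}$ consists of branches at infinity. So by (S), after renumbering, $f$ maps the branches at infinity of $C_j$ bijectively to those of $C_{j+1}$ for all $j<0$. For $j\le0$ we write
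$$\ell_j=\nu_j+\nu_j',\qquad \nu_j=c_j\operatorname{ord}_{\gamma_j},\qquad \nu'_j=c_j\operatorname{ord}_{\gamma'_j},$$
where $\gamma_j,\gamma_j'$ are the branches, and $\nu_j'=0$ if there is only one. We have $f_*\nu_j=\nu_{j+1}$ and $f_*\nu_j'=\nu'_{j+1}$. These relations define $\nu_j,\nu'_j$ for $j>0$. On a given completion, $q_j$ denotes the centre of $\nu_j$.

Let $\Omega$ be the compact set of limit points of $(\nu_j,\nu'_j)/t_j$ as $j\to-\infty$. It is invariant under the continuous map
$$T(\eta,\eta')=\frac{(f_*\eta,f_*\eta')}{(\eta+\eta')(f^*H)}.$$
For $(\eta,\eta')\in\Omega$ we have $\eta+\eta'\in\mathcal C_1$. The normalizations of the nonzero components are called *limit valuations*. They have finite depth. When discussing one of them, we label the branches so that it is a limit point of $\bar\nu_j$.

**Lemma 4.2.** *A limit valuation $x$ with $f^m_*x=\lambda^mx$ for some $m\geq1$ is divisorial.*

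*Proof.* Pass to an iterate so that $m=1$.

Suppose $x$ is irrational, centred at a crossing point of $Y$. On a toric blow-up, the pullbacks of the two coordinates become monomials times units at the centre of $x$. So whenever $r_Y\nu$ is near $x$, the map $f_*$ acts on the weights of $r_Y\nu$ by a fixed integer matrix $M$. The weights of $x$ form an irrational eigenvector with eigenvalue $\lambda$. Hence $\det M\ne0$, and $M$ is not a Jordan block. The other eigenvalue has modulus at most $\delta/\lambda\le\lambda$.

Therefore $M^2$ maps all small intervals about $x$ into themselves. Since $\bar\nu_j$ accumulates at $x$ as $j\to-\infty$, we get $r_Y\bar\nu_i=x$ for $i=0$ or $i=-1$. This is impossible, since the weights of a branch have rational ratio.

Suppose $x$ lies in no $\Gamma_Y$. Choose $Y$, and $Y'$ above it, so that the centres $p\in E$ and $p'\in E'$ of $x$ are smooth boundary points and $f:(Y',p')\to(Y,p)$ is regular. Near $p'$, the divisor $f^*H$ is a multiple of $E'$. So $\nu(f^*H)$ is constant on $U(p')$, equal to $\lambda$.

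For $y\in(v_{E'},x)$, put $B(y)=\{\nu:y\in[v_E,\nu]\}\subset U(p')$. By Lemma 4.1 with $G=1$, the point $f_\bullet y$ is no farther from $x$ than $y$ is. These distances are finite, so $f_\bullet y\in B(y)$. If $\nu\in B(y)$, then $\nu\ge y$ on $\mathcal O_{Y',p'}$, so $f_\bullet\nu\ge f_\bullet y$ on $\mathcal O_{Y,p}$. By (V2), $f_\bullet\nu\in B(y)$.

The $B(y)$ are thus forward invariant neighbourhoods of $x$ with intersection $\{x\}$. Hence $\bar\nu_0=x$, which is impossible since $\bar\nu_0$ has infinite depth. ∎

**Lemma 4.3.** *Suppose $f_*\operatorname{ord}_E=\lambda\operatorname{ord}_E$, and $\bar\nu_j\to v_E$ along a sequence of indices $j\to-\infty$. Then $f$ is parabolic in each of the following cases:*

*(a) along this sequence, $q_j$ is a constant point $q$ that is preperiodic for $f_E$;*

*(b) $\deg f_E\ge2$.*

*Proof.* (a) Using (5), shift the sequence and pass to an iterate so that $q$ is fixed. Blow up so that $q$ is a crossing point. Small slopes transform by $s\mapsto ms/(\lambda+as)$, where $m\le\delta/\lambda\le\lambda$.

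If $m<\lambda$ or $a\ge0$, small slopes do not increase. Then $\nu_0$ would be centred at $q$ with arbitrarily small slope, which is absurd. So $m=\lambda$, $\delta=\lambda^2$ and $a<0$.

Let $\mu_s$ be the monomial valuation at $q$ with weights $(1,s)$. Take $1/s=L'+n|a|/\lambda$, with $L'$ a large constant. By (5), $f^n_*\mu_s$ has weights $\lambda^n(L's,s)$. Thus $G_n(\mu_s)=O(1/n)$, whereas $G_n(\operatorname{ord}_E)=b_E$. By (B), $d_n/\lambda^n$ is unbounded.

(b) Let $\hat h$ be the canonical height of $f_E$. Let $B$ bound $\hat h$ on the indeterminacy points of $f:Y\dashrightarrow Y$ in $E$, and on $q_0$ if $q_0\in E$. Suppose $j<0$, $q_j\in E$ and $\hat h(q_j)>B$. Then the forward orbit of $q_j$ avoids indeterminacy, so $q_0=f_E^{|j|}(q_j)$ has height greater than $B$. This is a contradiction.

By (S) and Northcott, the $q_j\in E$ with $j\le0$ form a finite set. So $q_j$ is a constant $q$ along a subsequence. By (5), every $f_E^i(q)$ belongs to this finite set. Hence $q$ is preperiodic, and (a) applies. ∎

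## 5. The loxodromic case

**Lemma 5.1.** *No chain is slow.*

*Proof.* Consider a slow chain. By (2), $\ell_j/t_j\to\theta$ as $j\to+\infty$. By (S), $\theta$ is a sum of at most two valuations. They have finite depth, so they are not curve branches.

Each $\theta_Y$ is nef, by (1). By (4), the number $\ell_j(\theta_Y)\ge0$ is nonincreasing in $Y$. It is constant once no summand of $\theta$ is centred at a point of $C_j$. Let $I_j$ be its final value.

For $Y''$ above $Y$, the class $\theta_Y-\theta_{Y''}$ is an effective boundary class. Let $f^*\theta_Y$ be defined on $Y'$. Pull back by $f$, project to $Y'$, and take the limit over $Y''$. This shows that $f^*\theta_Y-\lambda\theta_{Y'}$ is an effective boundary class. Hence $I_{j+1}\ge\lambda I_j$. But $I_j\le\ell_j(\theta_{Y_0})=O(t_j)=O(\kappa^j)$ as $j\to+\infty$. So all $I_j$ vanish.

Suppose $\theta_Y^2>0$ for all $Y$. Given $m$, choose $Y$ on which $C_1,\dots,C_m$ are orthogonal to $\theta_Y$. All but at most four boundary components are also orthogonal to $\theta_Y$. By the Hodge index theorem, these curves have linearly independent classes. So
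$$m-4\le\operatorname{rank}\mathrm{NS}(Y)-\#\{\text{components of }\Delta\}.$$
The right side does not depend on $Y$, a contradiction for large $m$.

Thus $\theta_Y^2=0$ for some $Y$. By (4) and nefness, $\theta_Y$ does not change under further blow-ups. So $C_j\cdot\theta_Y=0$ for all $j$. In the negative definite space $\theta_Y^\perp/\mathbb R\theta_Y$, only finitely many nonzero vectors can have pairwise nonnegative products. So almost all $C_j$ are numerically proportional to $\theta_Y$.

Two such curves are disjoint. They have linearly equivalent multiples, because $H^1(Y,\mathcal O)=0$. The resulting morphism $Y\to\mathbb P^1$ contracts every $C_j$, contradicting Lemma 2.1(a). ∎

By Proposition 2.3, $\eta+\eta'=\tau/\tau(H)$ for every $(\eta,\eta')\in\Omega$. By linear independence there are one or two limit valuations, and each satisfies $f^2_*x=\lambda^2x$. By Lemmas 4.2 and 4.3(b), after passing to an iterate, each has the form $v_E$ with
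$$f_*\operatorname{ord}_E=\lambda\operatorname{ord}_E,\qquad \deg f_E=1.$$
Fix a completion $Y$ containing these divisors. For each such $E$, choose a finite set $\Phi\subset E$ with the following property. For $q\in E\setminus\Phi$, both $q$ and $f_E(q)$ are smooth points of $\Delta$, and $f$ is regular at $q$ with analytic form
$$(z,w)\mapsto(z^\lambda,w),\qquad E=\{z=0\}.\tag{6}$$

**Step 1.** *There is a neighbourhood $U$ of $v_E$ such that, for $j<0$ with $\bar\nu_j\in U$:*

- *$q_j\in E$ is not periodic, and $q_{j+1}=f_E(q_j)$;*
- *$\nu_{j+1}(H)/(\lambda\nu_j(H))$ lies in $[1/2,2]$, and equals $1$ if $q_j\notin\Phi$.*

*The same holds for the second branch.*

Everything except non-periodicity follows from (5), (6) and continuity. If $q_j$ is periodic, its cycle meets $\Phi$ or contains $q_0$. So only finitely many periodic points occur. If they occurred with $\bar\nu_j$ arbitrarily near $v_E$, Lemma 4.3(a) would make $f$ parabolic.

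Consequently, along a run of consecutive negative indices with $\bar\nu_j\in U$, the quantity $\lambda^{-j}\nu_j(H)$ changes by a factor of at most $2^{|\Phi|}$.

**Step 2.** *For one of the branches, $\nu_j(H)/t_j$ is bounded away from zero as $j\to-\infty$.*

This is clear if there is one branch, or if there are two limit valuations. Otherwise, for each $\varepsilon>0$ and $j\ll0$, the inequality $\nu_j(H)\ge\varepsilon t_j$ implies $\bar\nu_j\in U$, and likewise for $\nu'_j$.

Put $r_j=\nu'_j(H)/\nu_j(H)$. By symmetry we may assume $r_j\le1$ for arbitrarily negative $j$. Suppose $r_j$ is unbounded as $j\to-\infty$. Then for each $L>1$ there are arbitrarily negative $i<i'$ with
$$r_i\le1,\qquad 1<r_j\le L\quad(i<j<i'),\qquad r_{i'}>L.$$
Choose $c$ with $f^*H\le cH$. Since $\bar\nu_i\in U$, we have $r_{i+1}\le2c$. Both branches lie in $U$ for $i<j<i'$, so $r_{i'}\le2c\cdot4^{|\Phi|}$. This is false for large $L$, which proves Step 2.

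All limit points of $\bar\nu_j$ are now limit valuations. There are at most two, and $f_\bullet$ fixes them. So $\bar\nu_j$ converges to one of them, say $v_E$. By Step 1, for $j\ll0$ the $q_j$ are distinct points of $E\setminus\Phi$.

**Step 3.** *For $j\ll0$, the curves $C_j$ have bounded degree, and $C_j=f^{-1}(C_{j+1})$ near $q_j$.*

Suppose the germ (6) maps a branch $\gamma$ onto a branch $\gamma^+$ with degree $e\le\lambda$. Then $e(\gamma^+\cdot E)=\lambda(\gamma\cdot E)$. So $\gamma\cdot E\le\gamma^+\cdot E$, and equality means that $\gamma$ is the whole preimage of $\gamma^+$.

The positive integers $\gamma_j\cdot E$ are therefore constant for $j\ll0$. Step 2 now bounds $C_j\cdot H$. If $\gamma'_j$ passes through $q_j$, then $\gamma'_{j+1}$ passes through $q_{j+1}$. So for $j\ll0$ this happens always or never, and in the first case the same argument applies to $\gamma'_j$. This proves Step 3.

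**Step 4.** Let $M$ be the closure of $\{(C_j,q_j):j\le J\}$ in the product of the Chow variety with $E$. Take $J$ so negative that $M$ no longer depends on it. Let $D$ be the degree bound from Step 3.

For fixed $n$, consider the following constructible condition on a pair $(\Gamma,q)$:

> The curve $\Gamma$ is irreducible and passes through $q$ on $Y$. The points $f_E^{-i}(q)$, $1\le i\le n$, avoid $\Phi$. Near $f_E^{-n}(q)$, the set $f^{-n}(\Gamma)$ coincides with an irreducible curve $\Gamma^-$ of degree at most $D$.

It holds for all $(C_j,q_j)$ with $j\ll0$, hence on a dense open subset of $M$.

If $\dim M\ge2$, this open set contains two pairs $(\Gamma_1,q)$ and $(\Gamma_2,q)$ with $\Gamma_1\ne\Gamma_2$. By (6), the distinct curves $\Gamma_1^-,\Gamma_2^-$ have local intersection number at least $\lambda^n$. For large $n$ this contradicts the bound on their degrees. So $\dim M\le1$, contradicting Lemma 2.1(b).

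The loxodromic case is therefore impossible.

## 6. The elliptic case

Put $G=\limsup G_n$. By (B), $G$ is bounded and is continuous on each $\Gamma_Y$. It is nonincreasing along paths leaving $\Gamma_0$, and $G(f_*\nu)=\lambda G(\nu)$. By (H2), there is $c>0$ such that every $\alpha\in\mathcal C_1$ satisfies
$$\alpha(f^{n*}H)\ge\frac{\delta^nH^2}{2d_n}\ge c\lambda^n.$$

Choose $(\eta,\eta')$ in a minimal compact $T$-invariant subset of $\Omega$. It is recurrent under every power of $T$. If $G(\eta)=0$, the first component of $T^n(\eta,\eta')$ tends to zero, so $\eta=0$ by recurrence. The same holds for $\eta'$.

Let $x$ be the normalization of a nonzero component, and put $x_n=f^n_\bullet x$. Then $G(x_n)>0$, each $x_n$ has finite depth, and $x$ is recurrent under every power of $f_\bullet$.

**Lemma 6.1.** *The point $x$ is periodic under $f_\bullet$.*

*Proof.* We have $G(r_{Y_0}x)\ge G(x)>0$. Choose a connected neighbourhood $I$ of $r_{Y_0}x$ in $\Gamma_0$ on which $G$ is bounded away from zero. Choose $m\geq1$ with $r_{Y_0}x_m\in I$. By monotonicity, $G$ is bounded away from zero on $[x,x_m]$, so $d_G(x,x_m)<\infty$. Replace $f$ by $f^m$.

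Let $S=\bigcup_n[x_n,x_{n+1}]$ be the convex hull of the orbit. The image of a segment contains the segment joining the images of its endpoints. So by induction and Lemma 4.1, $G>0$ on $S$, the metric $d_G$ is finite on $S$, and $f_\bullet$ is non-expanding there. Recurrence and lower semicontinuity give
$$d_G(x_i,x_j)\le\lim_{n\to\infty}d_G(x_{i+n},x_{j+n})\le d_G(x_{i+1},x_{j+1})\le d_G(x_i,x_j).$$
Hence $f_\bullet$ embeds $S$ isometrically in itself.

Suppose $S$ has a branch point. It is divisorial, say $v_E$, and $f_*\operatorname{ord}_E=e\operatorname{ord}_{E'}$. Consider a direction $q\in E$ of $S$ at $v_E$, where $f_E$ has local degree $m_q$. By (5), lengths in this direction are initially multiplied by $em_q/\lambda^2$. So $em_q=\delta\ge e\deg f_E$.

Thus $f_E:\mathbb P^1\to\mathbb P^1$ is totally ramified at three points. Therefore $\deg f_E=1$ and $e=\delta$. The image of a branch point is a branch point, so we can repeat this argument. It gives $\operatorname{ord}_E(f^{n*}H)\ge\delta^n=\lambda^{2n}$, contradicting (B).

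So $S$ is an interval, and $f_\bullet^2$ acts on it by a translation. By recurrence the translation is trivial. ∎

Since $G(x)>0$, periodicity gives $f^m_*x=\lambda^mx$ for some $m$. By Lemma 4.2, the nonzero components of $(\eta,\eta')$ are divisorial. Pass to an iterate fixing their normalizations. Then $\alpha=\eta+\eta'$ is a class on a completion $Y$, and $f_*\alpha=\lambda\alpha$.

The class $f^*\alpha-\lambda\alpha$ has square zero and is orthogonal to $f^*H$. So it vanishes. Let $E$ be the divisor of one of the components. Then $\alpha\cdot E>0$, and the projection formula gives
$$\lambda\,(\alpha\cdot E)=f^*\alpha\cdot E=\deg f_E\,(\alpha\cdot E),$$
where the middle product uses the strict transform of $E$ on a model resolving $f$. Hence $\deg f_E=\lambda>1$. By Lemma 4.3(b), $f$ is parabolic, a contradiction.

## 7. The parabolic case

### An invariant fibration

The Hodge index theorem gives $d_n\ge\lambda^nH^2$. So the degree of $\sum_n s^nf^{n*}H$ tends to infinity as $s\uparrow1/\lambda$. Let $\theta\in\mathcal C_1$ be a limit point of the normalized sums. Then $f^*\theta=\lambda\theta$, and hence $f_*\theta=\lambda\theta$. Each projection $\theta_Y$ is nef and is the class of an effective boundary divisor.

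By (H2), $\beta(f^{n*}H)/\lambda^n$ is unbounded for every $\beta\in\mathcal C$ with $\beta^2>0$. In particular $\theta^2=0$.

Every nonempty compact subset of $\mathcal C_1$ invariant under normalized $f_*$ contains $\theta$. Otherwise $\alpha\cdot\theta\ge c>0$ on that set. Then $\alpha(f^{n*}H)\le c^{-1}\lambda^n\,\alpha\cdot\theta$ for any $\alpha$ in it, and $\beta=\alpha+\theta$ contradicts the preceding paragraph. So $\theta$ is a limit point of $\ell_j/t_j$ both as $j\to-\infty$ and as $j\to+\infty$.

The first limit gives $\theta=\eta+\eta'$ with $(\eta,\eta')\in\Omega$. By linear independence and Lemma 4.2, the summands are divisorial. So $\theta$ is a nef effective boundary class of square zero on a completion $Y$. The intersection matrix of its support has a positive kernel vector, hence a positive integral one. This gives an effective integral boundary divisor $F$ whose class is proportional to $\theta$.

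Let $\epsilon:Y'\to Y$ resolve $f$, and let $\Delta'$ be the reduced preimage of $\Delta$ under $\epsilon$. The logarithmic ramification divisor $K_{Y'}+\Delta'-f^*(K_Y+\Delta)$ is effective. Intersecting it with the nef class $\epsilon^*F\equiv f^*F/\lambda$ gives
$$(1-\lambda)\,F\cdot(K_Y+\Delta)\ge0.$$
Since $F\cdot\Delta>0$, we get $F\cdot K_Y<0$. By Riemann–Roch a multiple of $F$ moves. As $F$ is nef with $F^2=0$, we obtain a fibration $\pi:Y\to\mathbb P^1$ with fibre class proportional to $\theta$. The relation $f^*\theta=\lambda\theta$ gives $\pi\circ f=g\circ\pi$ with $\deg g=\lambda\geq2$.

The horizontal boundary components are those with $\theta(E)>0$, that is, the divisors of $\eta$ and $\eta'$. After passing to an iterate, $f_*\operatorname{ord}_E=\lambda\operatorname{ord}_E$ for each of them. So $f^*H-\lambda H$ is vertical.

### A superattracting point

By Lemma 2.1(a), all $C_j$ are horizontal. So $\ell_j(F)=\lambda^j\ell_0(F)>0$. Since $\theta$ is a limit point of $\ell_j/t_j$ as $j\to+\infty$ and $\theta(F)=0$, the sequence $t_j/\lambda^j$ is unbounded for $j\ge0$. Label the branches so that $\nu_j(H)/\lambda^j$ is unbounded for $j\ge0$.

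The points $\pi(q_j)$, $j\in\mathbb Z$, form a full $g$-orbit of bounded degree over $K$. By Northcott, applied to the canonical height of $g$, this orbit is a cycle. Pass to an iterate so that it is a fixed point $o$, of local degree $m$. Put $F_o=\pi^*o$. Since $f^*H-\lambda H$ is vertical,
$$\nu_{j+1}(F_o)=m\,\nu_j(F_o),\qquad \nu_{j+1}(H)=\lambda\nu_j(H)+O(\nu_j(F_o)).$$
If $m<\lambda$, then $\nu_j(H)=O(\lambda^j)$, which is false. So $m=\lambda$ and $g^{-1}(o)=\{o\}$. The sequence $R_j=\nu_j(H)/\nu_j(F_o)$, $j\ge0$, is unbounded and has bounded increments.

Blow up so that, at each point $q$ where $F_o$ meets a horizontal boundary component $E$, both $\Delta$ and $\Delta\cup F_o$ are locally $\{zw=0\}$, with $E=\{z=0\}$. The map $f_E$ permutes the finite set $E\cap F_o$. After passing to an iterate it fixes each of these points, with local degree $\lambda$.

When $R_j$ is large, $\nu_j$ is centred at one of these points $q$ and has small slope $s$. There $R_j$ is an increasing affine function of $1/s$. By (5), $\nu_{j+1}$ has the same centre, and $1/s$ changes by $a(q)/\lambda$. If $a(q)\le0$ whenever $R_j$ is large, then $R_j$ would be bounded. So for some $j$ we have $a=a(q)>0$ and $s<1/L$, with $L$ as in (5).

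Fix this $j$ and put $\zeta=z/w^L$. A branch at infinity $\gamma$ of $C_j$ passes through the origin $\xi$ of the chart $(\zeta,w)$. At $\xi$,
$$\zeta\circ f=\zeta^\lambda w^a\cdot\text{unit},\qquad w\circ f=w^\lambda\cdot\text{unit}.\tag{7}$$

### The trap

**Lemma 7.1.** *An infinite set $\Sigma\subset K$ that is integral over a finitely generated subring of $K$ is unbounded for some absolute value of $K$.*

*Proof.* By Noether normalization, $\Sigma$ is integral over a ring $R_0=\mathbb Z[1/m][T_1,\dots,T_r]$ with $K$ finite over $\operatorname{Frac}R_0$. The coefficients of the characteristic polynomials of elements of $\Sigma$ form an infinite subset of $R_0$.

If their degrees, or their $p$-adic Gauss norms for some $p\mid m$, are unbounded, they are unbounded for the corresponding absolute value. Otherwise they lie in a lattice in a finite-dimensional space of polynomials. They are then unbounded under evaluation at some point of $\mathbb C^r$ with algebraically independent coordinates. In each case, one of the finitely many extensions of that absolute value to $K$ is unbounded on $\Sigma$. ∎

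Let $t$ be a coordinate on the smooth projective model of $C_j$, with its pole at $\gamma$. It is integral over $K[C_j]$. So its values at the orbit points on $C_j$ form an infinite set, integral over a finitely generated ring. By Lemma 7.1, there is an absolute value for which a subsequence of the orbit converges to $\xi$.

We conclude as in [JW]. By (7), a small bidisc about $\xi$ is forward invariant, so the whole orbit converges to $\xi$. Put $u_n=-\log|w(P_n)|$ and $v_n=-\log|\zeta(P_n)|$. Then
$$u_{n+1}=\lambda u_n+O(1),\qquad v_{n+1}=\lambda v_n+a u_n+O(1).$$
Since $u_n\to\infty$, the sequence $u_n/\lambda^n$ has a finite positive limit. Since $a>0$, we get $v_n/u_n\to\infty$.

On the other hand, $C_j$ is not the curve $\{\zeta=0\}$. Its local equation therefore gives $|w|^b=O(|\zeta|)$ on $C_j$ near $\xi$, for some $b$. So $v_n\le bu_n+O(1)$ whenever $P_n\in C_j$. This can hold for only finitely many $n$, contradicting that $C_j$ is heavy.

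All three cases are impossible. Hence no heavy curve exists, and Theorem A is proved. ∎

## References

- [Ab] M. Abboud, *On the dynamics of endomorphisms of affine surfaces*, arXiv:2311.18381.
- [Be] J. Bell, *A generalised Skolem–Mahler–Lech theorem for affine varieties*, J. London Math. Soc. 73 (2006).
- [BGT] J. Bell, D. Ghioca, T. Tucker, *The dynamical Mordell–Lang problem for étale maps*, Amer. J. Math. 132 (2010).
- [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Degree growth of meromorphic surface maps*, Duke Math. J. 141 (2008).
- [DF] J. Diller, C. Favre, *Dynamics of bimeromorphic maps of surfaces*, Amer. J. Math. 123 (2001).
- [FJ1] C. Favre, M. Jonsson, *The Valuative Tree*, Lecture Notes in Math. 1853 (2004).
- [FJ2] C. Favre, M. Jonsson, *Dynamical compactifications of $\mathbb C^2$*, Ann. of Math. 173 (2011).
- [GR] W. Gignac, M. Ruggiero, *Local dynamics of non-invertible maps near normal surface singularities*, Mem. Amer. Math. Soc. 272 (2021).
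- [GT] D. Ghioca, T. Tucker, *Periodic points, linearizing maps, and the dynamical Mordell–Lang problem*, J. Number Theory 129 (2009).
- [GX] D. Ghioca, J. Xie, *The dynamical Mordell–Lang conjecture for skew-linear self-maps*, IMRN (2020).
- [JW] M. Jonsson, E. Wulcan, *Canonical heights for plane polynomial maps of small topological degree*, Math. Res. Lett. 19 (2012).
- [La] S. Lang, *Integral points on curves*, Publ. Math. IHÉS 6 (1960).
- [Mo] A. Moriwaki, *Arithmetic height functions over finitely generated fields*, Invent. Math. 140 (2000).
- [Po] B. Poonen, *$p$-adic interpolation of iterates*, Bull. London Math. Soc. 46 (2014).
- [Re] D. Rees, *Izumi's theorem*, in *Commutative Algebra*, MSRI Publ. 15 (1989).
- [X1] J. Xie, *Dynamical Mordell–Lang conjecture for birational polynomial morphisms on $\mathbb A^2$*, Math. Ann. 360 (2014).
- [X2] J. Xie, *The dynamical Mordell–Lang conjecture for polynomial endomorphisms of the affine plane*, Astérisque 394 (2017).
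- [X3] J. Xie, *Around the dynamical Mordell–Lang conjecture*, arXiv:2307.05885.
- [X4] J. Xie, *Algebraic dynamics and recursive inequalities*, preprint (2024).
- [XY] J. Xie, S. Yang, *Height arguments toward the dynamical Mordell–Lang problem in arbitrary characteristic*, arXiv:2504.01563.
- [XYZ] J. Xie, S. Yang, A. Zheng, *Dynamical Mordell–Lang conjecture for split self-maps of affine curve times projective curve*, arXiv:2602.08608.
- [YZ] S. Yang, A. Zheng, *On the DML(1) property for regular endomorphisms of affine spaces: multiplicities of points at infinity*, arXiv:2610.05850.
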